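# Normal toric ideals with no Gomory family and no Gröbner basis of bounded degree

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every $D$ we construct a normal lattice polytope of dimension six such that every monomial initial ideal of its toric ideal has an embedded prime and a minimal generator of degree greater than $D$. This answers in the negative the question of Hoşten and Thomas whether every normal matrix has a Gomory family of integer programs. It disproves the conjecture that normal, or Cohen–Macaulay, toric ideals have a Cohen–Macaulay initial ideal. It also disproves Sturmfels' conjecture that a graded normal toric ideal of dimension $d$ has a Gröbner basis of degree at most $d$, and shows that no function of $d$ can replace this bound. On the positive side, we prove a degree bound that depends only on the dimension and the number of vertices.

## 1. Introduction

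Let $A\subset\mathbb Z^d$ be a finite set that generates $\mathbb Z^d$ and spans a pointed cone. We also regard its elements as the columns of a matrix. The set $A$ is *normal* if $\mathbb NA=\operatorname{cone}(A)\cap\mathbb Z^d$. It is *graded* if some linear functional equals $1$ on $A$. The toric ideal $I_A$, over an arbitrary field, is generated by the binomials $x^u-x^{u'}$ with $Au=Au'$.

If $A$ is normal, then $I_A$ is Cohen–Macaulay [Ho]. If $A$ is also graded, then $I_A$ is generated in degree at most $d$ [St1, Thm. 13.14]. Three problems ask whether some initial ideal retains this good behaviour.

**Problem 1** (Hoşten–Thomas [HT, Problem 5.1]). If $A$ is normal, is there a generic cost vector $c$ for which the integer programs
$$\min\{c\cdot u: Au=b,\ u\in\mathbb N^A\},\qquad b\in\mathbb NA,$$
form a *Gomory family*? This means that each program is solved by a group relaxation that drops the nonnegativity constraints on a maximal simplex of the regular triangulation $\Delta_c$. Equivalently, the initial ideal $\operatorname{in}_c(I_A)$ has no embedded primes ([HT, Thm. 2.17] and [STV]).

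**Problem 2** (Sturmfels; see [OT, Question 1.1]). If $A$ is normal, or more generally if $I_A$ is Cohen–Macaulay, does $I_A$ have a Cohen–Macaulay monomial initial ideal? A positive answer is stated as a longstanding conjecture in [DHS].

**Problem 3** (Sturmfels' conjecture [St2, Conj. 2.8], as formulated in [OT, Conj. 1.2]; see also [BGT]). If $A$ is graded and normal, does $I_A$ have a Gröbner basis of degree at most $d$? Linear changes of coordinates are not allowed.

### Previous results

All three answers are positive when $A$ has a regular unimodular triangulation. This covers $d\le3$ (see [HT, Thm. 5.2]) and codimension two, by Dueck, Hoşten and Sturmfels [DHS]. More generally, the answers are positive when $A$ is *$\Delta$-normal*, meaning that it has a regular triangulation in which the points of $A$ in each cone form a Hilbert basis of that cone. This was proved by Hoşten and Thomas [HT, Thm. 4.7] for Problem 1, and by O'Shea and Thomas [OT] for Problems 2 and 3. For arbitrary graded $A$, there is the degree bound $(|A|-d)\operatorname{Vol}(A)$ [St2, Lemma 4.6].

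The known negative results concern stronger properties. There are normal configurations with no regular unimodular triangulation [FZ, OH], with no unimodular cover [BG], and that are not $\Delta$-normal [HT, OT]. Recently, matroid toric ideals without quadratic Gröbner bases were found [BCLLM, DFMR]. To my knowledge, all three problems have remained open.

### New results

**Theorem A.** *For every integer $D\ge3$ there is a graded normal set $A\subset\mathbb Z^7$, consisting of all lattice points of a six-dimensional polytope with $O(D^6)$ vertices, such that every monomial initial ideal of $I_A$*

1. *has a minimal generator of degree greater than $D$, and*
2. *has an embedded prime.*

Taking a pyramid adds a free variable and preserves both properties. A Cohen–Macaulay ideal has no embedded primes. Hence:

**Corollary.** *For every $d\ge7$, Problems 1, 2 and 3 have negative answers. Problem 3 still has a negative answer if the bound $d$ is replaced by any function of $d$.*

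In terms of integer programming, the matrix $A$ has seven rows and its columns form a minimal Hilbert basis. Yet for every generic cost, some program is solved by none of its Gomory relaxations. Also, some program has a non-optimal feasible point at $\ell_1$-distance greater than $2D$ from every better feasible point.

The second result gives a valid replacement for the bound in Problem 3.

**Theorem B.** *Let $A\subset\mathbb Z^d$, $d\ge2$, be graded and normal, and let $\operatorname{conv}(A)$ have $v$ vertices. Then $I_A$ has a Gröbner basis of degree at most*
$$3(d^2-1)\left(2\binom{v}{d+1}+1\right).$$

This bound does not involve the volume or the number of lattice points. For fixed $d\ge7$ and at most $v$ vertices, the worst-case degree of the best Gröbner basis therefore lies between $\Omega(v^{1/6})$ and $O(v^{d+1})$.

### The idea

We construct a closed lattice path in the plane that turns so slowly that any two consecutive blocks of it form a digital straight segment. We then build a normal polytope in which each such pair of blocks is modelled by fibers of the toric map. Every cost vector induces a single-valued function on the closed path. Because the path is closed, this function has a wide hill somewhere, and a Gröbner basis must cross that hill in one move.

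Cyclic obstructions of a simpler kind are a familiar way to rule out regular triangulations, as in [OH]. The proofs below use no computer calculation.

### Standard facts

The *$A$-degree* of $x^u$ is $Au$. A *fiber* is the set of all monomials of one $A$-degree. The *cost* of $x^u$ is $c\cdot u$, and $c$ is *generic* if every fiber has a unique cheapest monomial. These cheapest monomials are called *standard*. The other monomials span $M=\operatorname{in}_c(I_A)$. We use the following facts from [St1, Chs. 1, 2, 4 and Thm. 8.3].

- Every monomial initial ideal $M$ arises in this way, and the set of $c$ giving $M$ is open.
- The reduced Gröbner basis consists of binomials $x^u-x^{u'}$, where $x^u$ is a minimal generator of $M$, the monomial $x^{u'}$ is standard, and $u,u'$ have disjoint supports.
- The minimal primes of $M$ are the ideals $(x_a:a\notin\sigma)$, where $\sigma$ runs over the maximal simplices of the triangulation $\Delta_c$ of $\operatorname{cone}(A)$.

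## 2. Three lemmas in the plane

A *polygon* is the convex hull of a nonempty finite subset of $\mathbb Z^2$; points and segments are allowed. Write
$$P=\{(x,y):x\in J_P,\ f_P(x)\le y\le g_P(x)\},$$
where $J_P$ is the projection of $P$ to the first axis. Call $P$ *gentle* if all slopes of $f_P$ and $g_P$ lie in $[0,1]$, and $P$ contains a lattice point over every integer in $J_P$. Gentleness is preserved by lattice translations, by $P\mapsto-P$, and by Minkowski sums.

**Lemma 1.** *If $P_1,\dots,P_k$ are gentle, then every lattice point of $P_1+\dots+P_k$ is a sum of lattice points, one from each $P_i$.*

*Proof.* By induction we may take $k=2$. Let $z\in(P_1+P_2)\cap\mathbb Z^2$. The gentle polygons $P=P_1$ and $R=z-P_2$ intersect. We must show that they share a lattice point. Suppose they do not, and put $J=J_P\cap J_R$.

Over an integer $i\in J$, the lowest lattice points of $P$ and $R$ have heights $\lceil f_P(i)\rceil$ and $\lceil f_R(i)\rceil$. Each height increases by $0$ or $1$ when $i$ increases by $1$. Their difference is never zero, so it has constant sign. By symmetry, assume that $P$ is the higher one. Since there is no common lattice point,
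$$\lceil f_P(i)\rceil>\lfloor g_R(i)\rfloor\qquad\text{for all } i\in J\cap\mathbb Z. \tag{1}$$

Since $P\cap R\neq\emptyset$, the maximum of $g_R-f_P$ on $J$ is nonnegative. It is attained at an endpoint of $J$ or at a breakpoint of $f_P$ or $g_R$. At such a point $i$, either $(i,f_P(i))$ is a vertex of $P$ or $(i,g_R(i))$ is a vertex of $R$. Thus $i$ is an integer, $f_P(i)\le g_R(i)$, and one of these two numbers is an integer. This contradicts (1). ∎

A *digital segment* is a sequence $(i,\lfloor\ell(i)\rfloor)$, indexed by a finite interval of integers, where $\ell$ is an affine function with slope in $[0,1]$. Its steps are $(1,0)$ or $(1,1)$, and its convex hull is gentle. The hull lies in the strip $\ell(x)-1<y\le\ell(x)$, so it contains no lattice points other than those of the sequence.

Define the lattice automorphism
$$\rho(x,y)=(x-y,\,x).$$
It satisfies $\rho(1,0)=(1,1)$ and $\rho^3=-1$. The next lemma uses the classical relation between Farey neighbours and digital segments (Christoffel words).

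**Lemma 2.** *Let $N\ge2$. There are integers $m\ge6$ and $L$ with $m=O(N^2)$, integers $(n_j)_{j\in\mathbb Z}$, and points $(p_i)_{i\in\mathbb Z}$ of $\mathbb Z^2$ such that:*

- *$n_{j+m}=n_j+L$ and $p_{i+L}=p_i$;*
- *$N\le n_{j+1}-n_j\le N^2$;*
- *for each $j$, the sequence $(p_i)_{n_j\le i\le n_{j+2}}$ is the image of a digital segment under a power of $\rho$.*

*Proof.* Let $0/1=a_0/b_0<\dots<a_k/b_k=1/1$ be the Farey sequence of order $2N$, and put $u_j=(b_j,a_j)$. By the standard properties of Farey sequences, $u_j,u_{j+1}$ is a basis of $\mathbb Z^2$ and $b_j+b_{j+1}>2N$. Put $\kappa_j=N$ if $b_j<N$, and $\kappa_j=1$ otherwise. Then $N\le\kappa_jb_j\le N^2$, and at least one of $\kappa_j,\kappa_{j+1}$ equals $1$.

For $0\le j\le k$, let *block $j$* be the path
$$(i,\lfloor ia_j/b_j\rfloor),\qquad 0\le i\le\kappa_jb_j,$$
from $0$ to $\kappa_ju_j$. We claim that for $j<k$, block $j$ followed by a translate of block $j+1$ is a digital segment.

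This concatenation is $(i,\lfloor f(i)\rfloor)$, where $f$ is the convex function whose graph is the broken line through
$$0,\qquad \kappa_ju_j,\qquad \kappa_ju_j+\kappa_{j+1}u_{j+1}.$$
Let $\ell\ge f$ be the chord joining its ends. In the basis $u_j,u_{j+1}$, the triangle between the two graphs has vertices $(0,0)$, $(\kappa_j,0)$ and $(\kappa_j,\kappa_{j+1})$. Since $\kappa_j=1$ or $\kappa_{j+1}=1$, all its lattice points lie on the graph of $f$. Hence $\lfloor f(i)\rfloor=\lfloor\ell(i)\rfloor$ for all $i$ in the range, which proves the claim.

Block $0$ consists of $N$ steps $(1,0)$, and block $k$ of $N$ steps $(1,1)$. So block $k$ is the image of block $0$ under $\rho$. We can therefore define blocks for all $j\in\mathbb Z$ by requiring block $j+k$ to be the image of block $j$ under $\rho$.

Concatenate translates of all the blocks, with block $j$ occupying the indices $n_j\le i\le n_{j+1}$. Since $\rho^6=1$ and $1+\rho+\dots+\rho^5=0$, the path repeats after $m=6k$ blocks. ∎

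**Lemma 3.** *With $m$ as in Lemma 2, there is a polygon $\Pi$ whose boundary lattice points are exactly its $m$ vertices $q_j$, $j\in\mathbb Z/m$, in cyclic order. The set $Q=\Pi\cap\mathbb Z^2$ has $O(N^6)$ elements, and there is a function $\nu:Q\to\mathbb N$ that vanishes at all $q_j$ and has the following property.*

*For every $\lambda\in\mathbb R^Q_{\ge0}$ with $\sum_q\lambda_q(q,1)\in\mathbb Z^3$, there is $\lambda^*\in\mathbb N^Q$ such that:*

- *$\sum_q\lambda^*_q(q,1)=\sum_q\lambda_q(q,1)$;*
- *for some $j$, the support of $\lambda^*$ contains no boundary points other than $q_j,q_{j+1}$;*
- *$\nu\cdot(\lambda^*-\lambda)\ge\|\lambda^*-\lambda\|_1$.*

*Proof.* The $m$ vectors $\rho^eu_j$, with $0\le e<6$ and $0\le j<k$, are primitive, point in distinct directions, and sum to zero. They are therefore the edge vectors of a convex $m$-gon $\Pi$ with primitive edges. Its perimeter is $O(N^3)$, so $|Q|=O(N^6)$. Two of its vertices are congruent modulo $2$, and their midpoint is an interior lattice point.

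Give this point height $1$ and the vertices height $0$. The upper convex hull induces the triangulation that joins this point to all edges. Insert the other interior lattice points one at a time by stellar subdivision, lifting each to a rational height slightly above the current upper hull.

We obtain a concave function $\nu\ge0$, zero on the boundary, whose domains of linearity form a triangulation using all of $Q$. By Pick's theorem this triangulation is unimodular. At every stage, the boundary vertices of each triangle lie in some pair $\{q_j,q_{j+1}\}$.

For a triangle $\sigma$ and $q\in Q$, let $\beta^{\sigma,q}\in\mathbb Z^Q$ be the vector of affine coordinates of $q$ with respect to $\sigma$, extended by zeros. Let $\mathbf 1_q$ be the unit vector. If $q$ is a vertex of $\sigma$, then $\beta^{\sigma,q}=\mathbf 1_q$. Otherwise $\nu\cdot(\beta^{\sigma,q}-\mathbf 1_q)>0$. After multiplying $\nu$ by a suitable large integer, $\nu$ is integral and
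$$\nu\cdot(\beta^{\sigma,q}-\mathbf 1_q)\ge\|\beta^{\sigma,q}-\mathbf 1_q\|_1\qquad\text{for all }\sigma,q. \tag{2}$$

Given $\lambda$, choose $\sigma$ such that the cone over $\sigma\times\{1\}$ contains $\sum_q\lambda_q(q,1)$. Put $\lambda^*=\sum_q\lambda_q\beta^{\sigma,q}$. This vector is nonnegative by the choice of $\sigma$, and integral by unimodularity. The required inequality follows from (2) and the triangle inequality. ∎

## 3. The polytope

Fix $D\ge3$ and apply Lemmas 2 and 3 with $N=4D$. Put
$$X_j=\operatorname{conv}\{p_i:n_j\le i\le n_{j+1}\},\qquad Z_j=\operatorname{conv}(X_j\cup X_{j+1}),$$
$$T=\operatorname{conv}\{(0,0),(1,0),(1,1)\}.$$
The triangle $3T-(2,1)$ contains the origin in its interior. Let $B$ be a positive integer multiple of it that contains $X_j$ and $-X_j$ for all $j$.

We will use two facts.

**(F1)** The lattice points of $X_j$ are exactly the $p_i$ with $n_j\le i\le n_{j+1}$. Every lattice point of $Z_j$ lies in $X_j$ or in $X_{j+1}$.

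**(F2)** Fix $j$. In any Minkowski sum of copies of $T,B,X_j,X_{j+1},Z_j$, every lattice point is a sum of lattice points of the summands.

Fact (F1) holds because two consecutive blocks form a digital segment, up to a power of $\rho$. For (F2), note that $\rho T=(1,1)-T$. So the images of $T$ and $B$ under all powers of $\rho$ are gentle. Hence a single power of $\rho$ makes all five polygons gentle, and Lemma 1 applies.

For $q\in Q$, put $Y_q=X_j$ if $q=q_j$, and $Y_q=B$ if $q$ is an interior point of $\Pi$. Let $e_0,e_1,e_2$ be the standard basis of $\mathbb Z^3$.

**Definition.** The set $A\subset\mathbb Z^2\times\mathbb Z^2\times\mathbb Z^3$ consists of the following vectors, where $y\in\mathbb Z^2$ and $q\in Q$:
$$
\begin{array}{lll}
\text{type 0:}&(y,0,e_0),&y\in T;\\
\text{type 1:}&(y,q,e_1),&y\in\nu(q)B;\\
\text{type 2:}&(y,q,e_2),&y\in\nu(q)B+Y_q.
\end{array}
$$

The set $A$ has rank $7$ and is graded by the sum of the last three coordinates.

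Each vertex of $\operatorname{conv}(A)$ comes from a vertex of one of the polygons in the definition. The triangle $T$ contributes at most three vertices, each interior $q$ at most six, and each $q_j$ at most $N^2+2$. So there are $O(D^6)$ vertices.

**Proposition 4.** *We have $\mathbb NA=\operatorname{cone}(A)\cap\mathbb Z^7$. In particular, $A$ generates $\mathbb Z^7$ and is the set of all lattice points of $\operatorname{conv}(A)$.*

*Proof.* Let $b=(y,\bar q,(k_0,k_1,k_2))$ be a lattice point of the cone, written as a nonnegative real combination of $A$. Let $\lambda_q$ be the total coefficient of the vectors of types 1 and 2 over $q$. Let $s_q$ be the total coefficient of those of type 2. Then
$$0\le s\le\lambda,\qquad \sum_q s_q=k_2,\qquad \sum_q\lambda_q(q,1)=(\bar q,\,k_1+k_2), \tag{3}$$
and by convexity
$$y\in W(\lambda,s):=k_0T+(\nu\cdot\lambda)B+\sum_q s_qY_q. \tag{4}$$
We make $\lambda$ and $s$ integral while preserving (3) and (4).

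*Step 1: making $\lambda$ integral.* Take $\lambda^*$ and $j$ from Lemma 3. Lower each $s_q$ to $\min(s_q,\lambda^*_q)$. The total mass removed is at most
$$\sum_q\max(\lambda_q-\lambda^*_q,0)=\tfrac12\|\lambda^*-\lambda\|_1.$$
Add the same total mass back without exceeding $\lambda^*$. This is possible because $\sum_q\lambda_q^*\ge k_2$. We obtain $s^*$ such that $(\lambda^*,s^*)$ satisfies (3) and
$$\|s^*-s\|_1\le\|\lambda^*-\lambda\|_1\le\nu\cdot(\lambda^*-\lambda).$$

For each $q$ we have $Y_q\subseteq B$ and $0\in Y_q+B$. It follows that
$$s_qY_q\subseteq s_q^*Y_q+|s_q^*-s_q|\,B,$$
by the first fact if $s_q\ge s_q^*$ and by the second otherwise. Summing over $q$ and using $0\in B$ gives $W(\lambda,s)\subseteq W(\lambda^*,s^*)$. Replace $(\lambda,s)$ by $(\lambda^*,s^*)$.

*Step 2: making $s$ integral at interior points.* Move as much mass of $s$ as possible from $q_j,q_{j+1}$ to interior points, subject to $s\le\lambda$. This can only enlarge $W$, because $X_j,X_{j+1}\subseteq B$. The total interior mass is now the integer
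$$\min\Big(k_2,\sum_{q\text{ interior}}\lambda_q\Big).$$
Redistribute it among the interior points so that each interior $s_q$ is an integer at most $\lambda_q$. This does not change $W$, since all interior $Y_q$ equal $B$.

*Step 3: the two remaining coordinates.* The sum $s_{q_j}+s_{q_{j+1}}$ is an integer. If its terms are not integers, their fractional parts are $\theta$ and $1-\theta$ for some $0<\theta<1$. Since $\theta X_j+(1-\theta)X_{j+1}\subseteq Z_j$, we get
$$y\in W(\lambda,\lfloor s\rfloor)+Z_j.$$
By (F2), $y$ is the sum of a point of $W(\lambda,\lfloor s\rfloor)$ and a lattice point of $Z_j$. By (F1), that lattice point lies in $X_j$ or $X_{j+1}$. Round the corresponding coordinate of $s$ up and the other one down. Then (4) holds, and so does (3), because $\lambda$ is integral.

*Step 4: assembling the vectors.* By (F2), $y$ is now a sum of $k_0$ lattice points of $T$, of $\nu\cdot\lambda$ lattice points of $B$, and of $s_q$ lattice points of $Y_q$ for each $q$.

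The points of $T$ give $k_0$ vectors of type 0. For each $q$, form $\lambda_q-s_q$ vectors of type 1, each using $\nu(q)$ of the points of $B$. Also form $s_q$ vectors of type 2, each using $\nu(q)$ of the points of $B$ and one of the points of $Y_q$. By (3), these elements of $A$ sum to $b$. ∎

## 4. Proof of Theorem A

Let $M=\operatorname{in}_c(I_A)$ be any monomial initial ideal. We name some of the variables:

- $t_1,t_2,t_3$ correspond to the vectors of type 0 with $y=(0,0),(1,0),(1,1)$;
- $z_j$ corresponds to $(0,q_j,e_1)$;
- $x_{j,i}$ corresponds to $(p_i,q_j,e_2)$, for $n_j\le i\le n_{j+1}$.

Here $z_{j+m}=z_j$ and $x_{j+m,i+L}=x_{j,i}$. By (F1) and $\nu(q_j)=0$, there are no other variables of types 1 and 2 over $q_j$.

Both parts of Theorem A come from the following proposition.

**Proposition 5.** *After renumbering $t_1,t_2,t_3$, there are a quadratic monomial $\mu$ in the other variables and monomials*
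$$w_1=t_1^{a_1}\ne1,\qquad w_2=t_2^{a_2}t_3^{a_3}\ne1,\qquad \max(\deg w_1,\deg w_2)\ge D,$$
*such that for all $\alpha\in\mathbb N^3$,*
$$\mu t^\alpha\in M\iff w_1\mid t^\alpha\ \text{ or }\ w_2\mid t^\alpha. \tag{5}$$

*Proof.* *Step 1: a function on the closed path.* Adding a linear function of $a\in A$ to the costs $c_a$ does not change $M$. The three vectors of type 0 are linearly independent, so we may assume that $t_1,t_2,t_3$ have cost $0$. Put
$$\varphi(j,i)=c(x_{j,i})-c(z_j).$$
After a small perturbation of the costs $c(x_{j,i})$, which does not change $M$, these numbers are distinct for distinct variables.

Let $\varphi(i)$ be the minimum of $\varphi(j,i)$ over the one or two blocks $j$ that contain the index $i$. Then $\varphi:\mathbb Z\to\mathbb R$ is $L$-periodic and injective on each period.

*Step 2: a hill of controlled width.* Let $l(i)$ and $r(i)$ be the least positive integers with
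$$\varphi(i-l(i))<\varphi(i),\qquad \varphi(i+r(i))<\varphi(i).$$
At a global minimum of $\varphi$, put $l(i)=r(i)=\infty$. Among the indices with $\max(l(i),r(i))\ge D$, choose $i$ with $\varphi(i)$ as large as possible. Write $l=l(i)$ and $r=r(i)$.

We claim that $l,r<2D$. Suppose $r\ge2D$. Since $L\ge2D$, all the values $\varphi(i+1),\dots,\varphi(i+2D-1)$ exceed $\varphi(i)$. Let the least of them be $\varphi(i')$. Then
$$l(i')=i'-i,\qquad r(i')\ge i+2D-i'.$$
One of these numbers is at least $D$, which contradicts the choice of $i$. The argument for $l$ is symmetric.

The interval $[i-l,i+r]$ thus has length less than $4D=N$, so it contains at most one block endpoint. Choose $j$ with
$$n_j<i-l<i+r<n_{j+2}. \tag{6}$$

*Step 3: the fibers.* For $n_j\le h\le n_{j+2}$, a *marker at $h$* is one of the monomials
$$x_{j,h}\,z_{j+1},\qquad x_{j+1,h}\,z_j,$$
whenever it is defined. A marker at $h$ has $A$-degree $(p_h,\ q_j+q_{j+1},\ e_1+e_2)$. With $C=c(z_j)+c(z_{j+1})$, the two markers cost $\varphi(j,h)+C$ and $\varphi(j+1,h)+C$.

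So every marker at $h$ costs at least $\varphi(h)+C$. By (6), some marker at $h$ attains this cost when $i-l\le h\le i+r$. Let $\mu$ be the cheapest marker at $i$.

A monomial in the fiber of $\mu t^\alpha$ contains exactly one variable of type 1 and one of type 2. Their points in $Q$ sum to $q_j+q_{j+1}$. Since $[q_j,q_{j+1}]$ is a primitive edge of $\Pi$, these points are $q_j$ and $q_{j+1}$. The monomial is therefore $\mu't^{\alpha'}$, where $\mu'$ is a marker at some $h$. Comparing the remaining coordinates of the $A$-degree gives
$$\alpha'=\alpha-\pi(p_h-p_i),\qquad\text{where }\ \pi(\xi,\eta)=(-\xi,\ \xi-\eta,\ \eta).$$
Let $\gamma(h)\in\mathbb N^3$ be the positive part of $\pi(p_h-p_i)$. We have shown that the markers at $h$ occur in the fiber of $\mu t^\alpha$ if and only if $t^{\gamma(h)}$ divides $t^\alpha$.

*Step 4: monotonicity.* For some $e$, each step of the path between $n_j$ and $n_{j+2}$ equals $\rho^e(1,0)$ or $\rho^{e+1}(1,0)$. The images under $\pi$ of the six vectors $\rho^e(1,0)$ are, in cyclic order,
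$$(-1,1,0),\ (-1,0,1),\ (0,-1,1),\ (1,-1,0),\ (1,0,-1),\ (0,1,-1).$$
Up to a permutation of coordinates and a common sign, any two consecutive ones are $(1,-1,0)$ and $(1,0,-1)$. Renumber $t_1,t_2,t_3$ accordingly.

Then $t^{\gamma(h)}=t_1^{|h-i|}$ for $h$ on one side of $i$. For $h$ on the other side, $t^{\gamma(h)}$ is a monomial of degree $|h-i|$ in $t_2,t_3$. On each side, $\gamma(h)$ is coordinatewise nondecreasing as $h$ moves away from $i$.

Now $\mu t^\alpha\in M$ exactly when its fiber involves a marker cheaper than $\mu$. There is no cheaper marker at any $h$ with $i-l<h<i+r$. There are cheaper markers at both $i-l$ and $i+r$. By monotonicity, (5) holds with
$$\{w_1,w_2\}=\{t^{\gamma(i-l)},\,t^{\gamma(i+r)}\}.$$
These monomials have degrees $l$ and $r$. ∎

Let $w$ be one of $w_1,w_2$ with $\deg w\ge D$. Since $w_1$ and $w_2$ have disjoint nonempty supports, (5) gives
$$\mu w\in M,\qquad \mu w'\notin M\ \text{ for every proper divisor } w' \text{ of } w. \tag{7}$$

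**Proof of Theorem A(1).** Some minimal generator of $M$ divides $\mu w$. Write it as $\mu_0w'$, with $\mu_0\mid\mu$ and $w'\mid w$. Then $\mu w'\in M$, so $w'=w$ by (7). Also $\mu_0\neq1$, because a monomial in $t_1,t_2,t_3$ is alone in its fiber. The generator therefore has degree greater than $D$. ∎

**Proof of Theorem A(2).** Suppose $M$ has no embedded primes. Then
$$M=\bigcap_\sigma M_\sigma,$$
where $\sigma$ runs over the maximal simplices of $\Delta_c$ and $M_\sigma$ is a monomial ideal primary to $(x_a:a\notin\sigma)$. Thus $M_\sigma$ is generated by monomials in the variables outside $\sigma$, and it contains a power of each such variable. We identify vectors with their variables.

*Step 1: a special simplex.* The monomial $w$ has degree at least $3$ and involves at most two variables. So the product $\bar w$ of its distinct variables is a proper divisor of $w$. By (7), $\mu\bar w\notin M_\sigma$ for some $\sigma$. Multiplying $\mu\bar w$ by any monomial in the variables of $\sigma$ keeps it outside $M_\sigma$, and hence outside $M$. By (5), it follows that:

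- $\sigma$ does not contain $t_1$;
- $\sigma$ does not contain both $t_2$ and $t_3$;
- $\sigma$ does not contain all the variables of $\bar w$.

On the other hand, $\sigma$ spans $\mathbb R^7$, so it contains a variable of type 0. Hence it contains exactly one, say $t$. There is also a variable $t'\ne t$ of type 0 that divides $\bar w$. In particular, $t'\notin M_\sigma$.

*Step 2: two standard monomials in one fiber.* Let $a,a'\in A$ be the vectors of $t,t'$, and put $\tau=\sigma\setminus\{a\}$. The six vectors of $\tau$ span the hyperplane $H$ on which the $e_0$-coordinate vanishes. This is a supporting hyperplane of $\operatorname{cone}(A)$, so $\sigma$ is the only maximal simplex containing $\tau$.

Let $\omega$ be the sum of the vectors of $\tau$, and let $x_\tau$ be the product of their variables. Since $a'-a\in H$, the lattice point $a'-a+k\omega$ lies in $\operatorname{cone}(\tau)$ for all large integers $k$. By Proposition 4, it is the $A$-degree of a standard monomial $g_k$.

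There is a maximal simplex $\sigma'$ with $g_k\notin M_{\sigma'}$ for infinitely many $k$. In these monomials, the exponents of the variables outside $\sigma'$ are bounded. Dividing their $A$-degrees by $k$ and passing to the limit gives $\omega\in\operatorname{cone}(\sigma')$. Since $\omega$ is in the relative interior of $\operatorname{cone}(\tau)$, we get $\tau\subset\sigma'$. Hence $\sigma'=\sigma$.

For any such $k$, both
$$t\,g_k\qquad\text{and}\qquad t'x_\tau^{\,k}$$
lie outside $M_\sigma$, so both are standard. They have the same $A$-degree $a'+k\omega$. They are distinct, because only the first is divisible by $t$. This is a contradiction. ∎

## 5. Proof of Theorem B

We choose a random cost and use a conformal decomposition into circuits, as in the proximity theorem of Cook, Gerards, Schrijver and Tardos [CGST]. In this section $A$ is any graded normal set in $\mathbb Z^d$, and $V\subseteq A$ is the vertex set of $\operatorname{conv}(A)$.

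*Choice of cost.* A *circuit* of $V$ is a nonzero linear relation $z\in\mathbb R^V$ of minimal support. Its support has at most $d+1$ elements and extends to a spanning $(d+1)$-subset of $V$. Such a subset carries only one relation up to scaling. So, up to scaling, there are at most $\kappa=\binom v{d+1}$ circuits. Put
$$\varepsilon=\frac1{2\kappa+1},\qquad \delta=\frac{\varepsilon}{d+1}.$$

For $c$ uniform in $[0,1]^V$ and a fixed circuit $z$, the event $|c\cdot z|<\varepsilon\|z\|_\infty$ has probability at most $2\varepsilon$. To see this, condition on all coordinates of $c$ except one where $|z_a|$ is largest. Since $2\varepsilon\kappa<1$, there is $c\in[0,1]^V$ with
$$|c\cdot z|\ge\varepsilon\|z\|_\infty\ge\delta\|z\|_1\qquad\text{for all circuits } z. \tag{8}$$
Give every point of $A\setminus V$ cost $2$. Order the monomials by cost, breaking ties by any term order.

For $u\in\mathbb R^A_{\ge0}$, let $u^*$ be a basic optimal solution of the linear program
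$$\min\{c\cdot x:Ax=Au,\ x\ge0\},$$
chosen to depend only on $Au$. It has at most $d$ nonzero entries. It is supported on $V$, since a non-vertex can be replaced by a cheaper convex combination of vertices.

Put $\Gamma(u)=c\cdot(u-u^*)$. This function is nonnegative, positively homogeneous and superadditive. It is therefore monotone in $u$.

*First estimate.* We claim that
$$\Gamma(u)\ge\delta\|u-u^*\|_1. \tag{9}$$
Replace each non-vertex in $u$ by a convex combination of vertices, obtaining $\bar u$. Then
$$c\cdot(u-\bar u)\ge\tfrac12\|u-\bar u\|_1\ge\delta\|u-\bar u\|_1.$$
The relation $\bar u-u^*$ is a sum of circuits $z$ whose signs conform to its own. Each of them satisfies $u^*+z\ge0$. So $c\cdot z\ge0$ by optimality, and then $c\cdot z\ge\delta\|z\|_1$ by (8). Adding these inequalities gives (9).

*Second estimate.* We claim that
$$\Gamma(u)\le2(d-1)\qquad\text{if }x^u\text{ is standard}. \tag{10}$$
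The vector $A(u^*-\lfloor u^*\rfloor)$ is a lattice point of the cone, of degree less than $d$. By normality it is a sum of at most $d-1$ elements of $A$. Adding these to $\lfloor u^*\rfloor$ gives an integer solution of cost at most $c\cdot u^*+2(d-1)$. This proves (10).

*The degree bound.* Let $x^u-x^{u'}$ belong to the reduced Gröbner basis. Then $x^{u'}$ and all proper divisors of $x^u$ are standard.

Suppose some $u_a\ge2$. Then $u\le2(u-\mathbf 1_a)$, so $\Gamma(u)\le4(d-1)$ by monotonicity and (10). Since $u$ and $u'$ have disjoint supports, (9) and (10) give
$$2\deg x^u=\|u-u'\|_1\le\frac{\Gamma(u)+\Gamma(u')}{\delta}\le\frac{6(d-1)}{\delta}.$$

Suppose instead that $x^u$ is squarefree. Remove one variable to get a standard monomial $x^{\tilde u}$. By (9) and (10), $\tilde u$ has at most $2(d-1)/\delta$ nonzero entries outside the support of $\tilde u^*$. Since $1/\delta\ge d+1$,
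$$\deg x^u\le1+d+\frac{2(d-1)}\delta\le\frac{3(d-1)}\delta.$$

In both cases the degree is at most $3(d-1)/\delta=3(d^2-1)(2\kappa+1)$. ∎

## 6. Concluding remarks

The failure of the Cohen–Macaulay property can be made proportional to the dimension. Let $A$ be as in Theorem A, and take the direct sum of $k$ copies of $A$. This set is graded and normal, with $d=7k$. Each of its monomial initial ideals is a sum of $k$ initial ideals of $I_A$ in disjoint sets of variables. The quotient therefore has an associated prime of dimension at most $6k$, and its depth is at most $6d/7$.

This paper does not settle Problems 1–3 for $d=4,5,6$. It also does not address the conjecture that smooth projectively normal toric varieties have quadratic Gröbner bases (see the discussion after [St2, Conj. 2.9]).
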